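\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Deformations along Minimal Components]{Deformations along the Boundaries of Minimal Components: \\ Saddle Connections, Fields of Definition, and Periodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
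We prove an analogue of Wright's cylinder deformation theorem for the part of a translation surface that is not covered by cylinders. The boundary curves of the horizontal minimal components, each weighted by its holonomy divided by its winding number, define a tangent vector to the $\GL(2,\R)$ orbit closure. In an orbit closure without rel, every saddle connection on almost every surface therefore produces a deformation. We also show that if such an orbit closure has rank at least two, then the periodic points in any cylinder lie on a single closed geodesic.
\end{abstract}

\section{Introduction}

This paper gives a new way to read tangent vectors to a $\GL(2,\R)$ orbit closure off a single translation surface, and uses the underlying degeneration to locate periodic points. \\ \vspace{-2mm}

\noindent \textbf{Background.} Let $(X,\omega)$ be a connected translation surface and let $\Sigma$ be a finite nonempty set consisting of its zeros and possibly some marked points. By Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}, its orbit closure is an affine invariant submanifold. If $\M$ is an affine invariant submanifold containing $(X,\omega)$, we write $T\subseteq H^1(X,\Sigma;\R)$ for the real part of the tangent space to a branch of $\M$ at $(X,\omega)$. Let $p$ be the projection to $H^1(X;\R)$. The rank of $\M$ is half the dimension of $p(T)$, and $\M$ has no rel if $p$ is injective on $T$. An oriented closed curve $\gamma$ in $X-\Sigma$ has a Poincar\'e dual $\gamma^*\in H^1(X,\Sigma;\R)$.

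Two saddle connections or cylinders are $\M$-parallel if their periods are proportional as functions on $T$. On almost every surface in $\M$, parallel saddle connections are $\M$-parallel. A point $x\notin\Sigma$ is periodic if marking it does not increase the dimension of the orbit closure. \\ \vspace{-2mm}

\noindent \textbf{Deformations along Minimal Components.} The horizontal foliation divides $X$ into cylinders and minimal components. Wright~\cite{Wcyl} proved that $\sum h_i\gamma_i^*\in T$, where $\gamma_i$ and $h_i$ are the core curves and heights of the horizontal cylinders. This theorem underlies much of the classification of orbit closures and of marked points, including Apisa~\cite{Apisa} and Apisa-Wright~\cite{AWmarked,AWhigh}. It gives no information in a direction that has saddle connections but no cylinders.

Let $K$ be the union of the horizontal saddle connections and the horizontal cylinders. We call the boundary components of a small regular neighborhood of $K$ the \emph{boundary curves} of the minimal components. For a boundary curve $\beta$, let $\ell(\beta)=\int_\beta\omega\in\R$. Let $2\kappa(\beta)$ be the number of horizontal separatrices, other than saddle connections, that start on $K$ and first leave the neighborhood through $\beta$. Up to sign, $\kappa(\beta)$ is the winding number of $\beta$. It is a positive integer, since a closed chain of saddle connections with no such separatrix on one side bounds a cylinder on that side.

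\begin{thm}\label{T1}
Let $\M$ be any affine invariant submanifold containing $(X,\omega)$. The endomorphism
\[ N(v)=\sum_\beta \frac{v(\beta)}{\kappa(\beta)}\,\beta^* \]
of $H^1(X,\Sigma;\R)$, where $\beta$ ranges over the boundary curves of the horizontal minimal components, maps $T$ into $T$. In particular,
\[ \tau:=\sum_\beta \frac{\ell(\beta)}{\kappa(\beta)}\,\beta^*\in T. \]
\end{thm}

There is no hypothesis on the rank, on the rel, or on the position of $(X,\omega)$ in $\M$. The second theorem identifies the vectors that arise. Let $T_K\subseteq T$ consist of the vectors that vanish on every path in $K$ with endpoints in $\Sigma$, and let $\perp$ denote the symplectic complement in $p(T)$.

\begin{thm}\label{T2}
In the setting of Theorem~\ref{T1}, $p(N(T))=p(T_K)\cap p(T_K)^\perp$.
\end{thm}

\begin{rem}
The closest earlier work is that of Benirschke~\cite{Ben} and Benirschke-Dozier-Grushevsky~\cite{BDG}, who use monodromy to constrain the equations of a linear subvariety near a given boundary point. The monodromy argument in Section~\ref{S:T1} follows theirs. What is new here is that every direction containing a saddle connection and a minimal component leads to an explicit boundary point, along a path that preserves $T$. Finding cylinders by passing to a horocycle limit is an idea of Smillie-Weiss~\cite{SW} and Wright~\cite{Wcyl}. Degenerations that collapse cylinders are studied in~\cite{MW,AWhigh}.
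\end{rem}

\noindent \textbf{Saddle Connections and Fields of Definition.} On a Veech surface, every saddle connection is parallel to a cylinder and so determines a tangent vector. The following extends the second statement to higher rank.

\begin{cor}\label{C1}
Suppose that $(X,\omega)\in\M$ has a horizontal saddle connection $e$ and no horizontal cylinder, and that all horizontal saddle connections are $\M$-parallel. If every vector in $T\cap\ker p$ vanishes on $e$, then $p(\tau)$ is nonzero and symplectically dual to a multiple of the period of $e$.

Consequently, $\M$ has no rel if and only if, on almost every surface in $\M$, each saddle connection is parallel to all the edges of some closed chain of saddle connections with nonzero holonomy.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{C1} given Theorems~\ref{T1} and~\ref{T2}:]
The space $p(T_K)$ is the hyperplane in $p(T)$ on which the period of $e$ vanishes. It contains its symplectic complement, which is a line, and by Theorem~\ref{T2} this line is $p(N(T))$. For $v\in T$ we have $v(\beta)=\ell(\beta)v(e)/\omega(e)$, so $N(T)$ is spanned by $\tau$. This proves the first claim and shows that some $\ell(\beta)$ is nonzero.

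If $\M$ has no rel, the required chain is either the boundary of a cylinder or the chain followed by such a $\beta$. Conversely, if every saddle connection is $\M$-parallel to a closed chain with nonzero holonomy, then a vector in $T\cap\ker p$ vanishes on all saddle connections and is zero.
\end{proof}

Wright~\cite[Theorem 1.9]{Wcyl} bounds the field of definition using ratios of circumferences of parallel cylinders. The same bound holds for boundary curves.

\begin{cor}\label{C2}
If $\ell(\beta_0)\neq0$ for some boundary curve $\beta_0$, then the field of definition of $\M$ is contained in the field generated by the ratios $\ell(\beta)/\ell(\beta_0)$. In particular, if some direction on a translation surface contains exactly one saddle connection, and this saddle connection is a loop, then the orbit closure is defined over $\Q$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{C2} given Theorem~\ref{T1}:]
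The vector $\tau/\ell(\beta_0)$ is defined over the field in question. Its projection to $p(T)$ is nonzero, since $\tau$ pairs with $\re\omega$ to give $\pm\sum\ell(\beta)^2/\kappa(\beta)$. By Theorem~\ref{T:basic} below, the monodromy orbit of this projection spans $p(T)$, and $\M$ has the same field of definition as $p(T)$. In the last situation, either $X$ is a torus with one marked point or there are two boundary curves, with equal holonomy up to sign.
\end{proof}

\noindent \textbf{Periodic Points in Higher Rank.} Periodic points were classified for strata of Abelian differentials by Apisa~\cite{Apisa} and for higher rank strata of quadratic differentials by Apisa-Wright~\cite{AWmarked}. A surface that is not a torus cover has finitely many of them, by M\"oller~\cite{Mol} and earlier work for Veech surfaces and by Eskin-Filip-Wright~\cite{EFW} in general. The key lemma of~\cite{Apisa} locates a periodic point in a cylinder, provided that two other classes of cylinders cross it in a prescribed way. The following result needs no such configuration.

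\begin{thm}\label{T3}
Suppose that the orbit closure $\M$ of $(X,\omega)$ has no rel.
\begin{enumerate}
\item Every straight segment from a periodic point to a point of $\Sigma$, or to another periodic point, is parallel to a saddle connection of $(X,\omega)$.
\item If a cylinder contains a periodic point, then the periods of the saddle connections on its top and those on its bottom span the same subspace of $T^*$.
\item If $\M$ has rank at least two, then all the periodic points in a given cylinder lie on one closed geodesic.
\end{enumerate}
\end{thm}

\begin{rem}
Square-tiled surfaces show that (3) fails in rank one. The theorem applies to every orbit closure in a minimal stratum and to the rank two, rel zero examples of~\cite{MMW,EMMW,Lam}. It falls short of classifying the periodic points of all higher rank orbit closures, and we do not know whether (3) holds in the presence of rel. We also do not settle any new case of the classification of orbit closures.
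\end{rem}

\noindent \textbf{Organization.} Section~\ref{S:Background} states the results that we cite. Section~\ref{S:Collapse} constructs a path in $\M$ that shrinks $K$ and nothing else. Theorems~\ref{T1},~\ref{T2}, and~\ref{T3} are deduced from this construction in Sections~\ref{S:T1},~\ref{S:T2}, and~\ref{S:T3} respectively.

\section{Background}\label{S:Background}

An affine invariant submanifold $\M$ is the image of a properly immersed orbifold that is linear in period coordinates. Suppose that a path in the stratum starts at $(X,\omega)\in\M$ and that its period vector stays in the parallel transport of $T\otimes\C$. Then the path stays in $\M$, and the transport of $T$ is the real tangent space to a branch of $\M$ at each of its points. We continue to denote this space by $T$.

\begin{thm}\label{T:basic}
Let $\M$ be an affine invariant submanifold.
\begin{enumerate}
\item \textup{(Avila-Eskin-M\"oller~\cite{AEM})} The space $p(T)$ is symplectic.
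\item \textup{(Filip~\cite{Falg,Fzero})} $\M$ is an algebraic variety, and its monodromy is Zariski dense in the symplectic group of $p(T)$.
\item \textup{(Wright~\cite{Wfield})} The spaces $T$ and $p(T)$ have the same field of definition.
\end{enumerate}
\end{thm}

A maximal collection of $\M$-parallel cylinders will be called an equivalence class.

\begin{thm}[Wright~\cite{Wcyl}]\label{T:W}
If the cylinders of an equivalence class have heights $h_i$ and consistently oriented core curves $\gamma_i$, then $\sum h_i\gamma_i^*\in T$.
\end{thm}

\begin{thm}[Smillie-Weiss~\cite{SW}]\label{T:SW}
The closure of every horocycle orbit in a stratum contains a horizontally periodic surface.
\end{thm}

We use two compactifications. The first is the moduli space of multi-scale differentials, which records the parts of a surface that shrink.

\begin{thm}[Bainbridge-Chen-Gendron-Grushevsky-M\"oller~\cite{BCGGM}]\label{T:MS}
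A stratum is Zariski open in the moduli space of multi-scale differentials, whose projectivization is compact. Let $b$ be a boundary point with two levels and no horizontal nodes. Suppose that the upper level has cone angle $2\pi\kappa_j$ at the $j$th node, and let $L$ be the least common multiple of the $\kappa_j$. Then $b$ has an orbifold chart that is a polydisk, in which the boundary is the zero set of one coordinate $t$ and the $j$th node is smoothed by the equation $uv=t^{L/\kappa_j}$.
\end{thm}

The second is the partial compactification of Mirzakhani-Wright, which discards the parts that shrink. A limit $(X_0,\omega_0)$ of a sequence $(X_n,\omega_n)$ in this sense may be disconnected. If $\Sigma_0$ is its set of marked points, including the former nodes, then the collapse maps identify $H^1(X_0,\Sigma_0)$ with a subspace of $H^1(X_n,\Sigma_n)$.

\begin{thm}[Mirzakhani-Wright~\cite{MW}, Chen-Wright~\cite{CW}]\label{T:CW}
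Suppose that $(X_n,\omega_n)\in\M$ converges to $(X_0,\omega_0)$.
\begin{enumerate}
\item The boundary of $\M$ in the stratum of $(X_0,\omega_0)$ is a $\GL(2,\R)$-invariant algebraic variety. Along a subsequence, the real tangent space to a branch of it at $(X_0,\omega_0)$ is $T\cap H^1(X_0,\Sigma_0;\R)$.
\item An irreducible invariant subvariety of a product of strata is a product of prime ones, meaning ones that are not products. If $\N$ is prime, then its projection to each factor is dense in an affine invariant submanifold, and locally in $\N$ the absolute periods of any one component determine those of the others.
\end{enumerate}
\end{thm}

\begin{lemma}\label{L:symp}
Let $\N$ be an irreducible invariant subvariety of a product of strata. The sum of the intersection forms of the components is nondegenerate on the projection of the real tangent space of $\N$ to absolute cohomology.
\end{lemma}
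\begin{proof}
We may assume that $\N$ is prime. Let $\N_1$ be the closure of its projection to the first factor, with real tangent space $T_1$. By Theorem~\ref{T:CW}, the space in question maps isomorphically to $p(T_1)$. The map $\N\to\N_1$ is dominant, so the monodromy of $\N$ has finite index in that of $\N_1$. It therefore acts irreducibly by Theorem~\ref{T:basic}. The kernel of the form is invariant under monodromy, and it is not the whole space because area is positive. Hence it is zero.
\end{proof}

\section{Shrinking the Horizontal Saddle Connections}\label{S:Collapse}

The next assumption is in force until the end of Section~\ref{S:T2}. Theorems~\ref{T1} and~\ref{T2} are trivial when it fails, since then $N=0$ and $T_K=0$.

\begin{ass}\label{A1}
The surface $(X,\omega)$ belongs to $\M$ and is not horizontally periodic.
\end{ass}

The components of $X-K$ are the minimal components. Every infinite horizontal ray in one of them is dense in it.

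\begin{defn}
A \emph{transversal system} is a finite set of disjoint closed geodesics $\gamma_i$ in $X-(K\cup\Sigma)$, oriented upward, together with weights $h_i>0$, such that each minimal component contains some $\gamma_i$ and $\sum h_i\gamma_i^*\in T$.
\end{defn}

\begin{lemma}\label{L:transversal}
Some surface in the horocycle orbit of $(X,\omega)$ has a transversal system.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:SW}, there are surfaces $X_n$ in the horocycle orbit that converge to a horizontally periodic surface $X_\infty$. After passing to a subsequence, the branches of $\M$ tangent to $T$ at the $X_n$ all belong to one branch through $X_\infty$.

The horizontal saddle connections of $X_n$ have lengths independent of $n$, so they accumulate on horizontal saddle connections of $X_\infty$. The horizontal cylinders of $X_n$ have heights and circumferences independent of $n$, so along a further subsequence they converge to horizontal cylinders of $X_\infty$. Call the remaining horizontal cylinders of $X_\infty$ new. Their total area is the area of $X-K$.

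Remove thin collars from the boundaries of the new cylinders, with total area less than half the area of any minimal component. For large $n$, what remains persists on $X_n$ as a collection of disjoint annuli, each a union of closed geodesics and each disjoint from $K$. By the choice of area, every minimal component contains one of these annuli. None of them is horizontal on $X_n$, since they avoid $K$. It follows that the new cylinders form a union of equivalence classes on $X_\infty$.

The core curves in one class are parallel on $X_n$, so orienting them upward there orients them consistently. Give each core curve the height of its cylinder on $X_\infty$ as its weight, and add the vectors provided by Theorem~\ref{T:W}.
\end{proof}

Horocycle flow does not change $T$, the boundary curves, or the numbers $\ell(\beta)$ and $\kappa(\beta)$. We may therefore suppose that $(X,\omega)$ itself has a transversal system. The construction below allows $K$ to be empty.

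Cut $X-K$ along the $\gamma_i$. Also cut along each horizontal separatrix that is not a saddle connection, from its endpoint in $\Sigma$ to the first point at which it meets some $\gamma_i$. Call these horizontal segments \emph{stems}. The pieces correspond to the intervals of the first return map to $\bigcup\gamma_i$, and so they are finitely many trapezoids. The left and right sides of each trapezoid lie on the $\gamma_i$. Its top consists of a stem, then a possibly empty chain of saddle connections, and then another stem. The same is true of its bottom.

\begin{defn}\label{D:path}
For $0<s\le1$, form $(X_s,\omega_s)$ using the same gluing pattern and the following changes.
\begin{enumerate}
\item Scale $K$, including its cylinders, by $s$.
\item Replace each segment of a $\gamma_i$ with holonomy $(x,y)$ by one with holonomy $(sx,y)$.
\item Replace each stem of length $\lambda$ that ends on $\gamma_i$ by one of length $s\lambda+h_i/2$.
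\end{enumerate}
\end{defn}

A trapezoid that runs from $\gamma_i$ to $\gamma_j$ is compressed horizontally by $s$ and then widened by $(h_i+h_j)/2$. It remains a trapezoid, so the definition makes sense.

\begin{prop}\label{P:path}
The surfaces $(X_s,\omega_s)$ lie in $\M$, and $T$ is tangent to a branch of $\M$ at each of them. As $s\to0$ the following hold.
\begin{enumerate}
\item In the sense of Mirzakhani-Wright, they converge to a surface $(X_0,\omega_0)$ that is covered by vertical cylinders with core curves $\gamma_i$. The subspace $H^1(X_0,\Sigma_0)$ consists of the classes that vanish on all paths in $K$ with endpoints in $\Sigma$.
\item If $K$ is empty, then the convergence takes place in the stratum of $(X,\omega)$.
\item If $K$ is nonempty, then a subsequence converges to a multi-scale differential with two levels and no horizontal nodes. The pinched curves are the boundary curves, and the upper level has cone angle $2\pi\kappa(\beta)$ at the node corresponding to $\beta$.
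\end{enumerate}
\end{prop}
\begin{proof}
Let $\sigma=\pm\sum h_i\gamma_i^*\in T$, with the sign chosen so that crossing $\gamma_i$ from left to right contributes $h_i$. Let $\eta$ be the class of the form that equals $\im\omega$ on the horizontal cylinders and vanishes elsewhere. It belongs to $T$ by Theorem~\ref{T:W}. Gradually widening the trapezoids joins $X$ to $X_1$ by a path with periods $[\omega]+r\sigma$, $0\le r\le1$. Moreover,
\[ [\omega_s]=s[\re\omega]+\sigma+i\big([\im\omega]-(1-s)\eta\big)\in T\otimes\C. \]
This proves the first sentence.

As $s\to0$, each trapezoid converges to a rectangle. The only sides that degenerate are the saddle connections in $K$. Gluing the rectangles along the stems and the $\gamma_i$ produces $(X_0,\omega_0)$, and the collapse maps contract exactly the components of $K$. This proves (1) and (2).

Fix a boundary curve $\beta$. It crosses $2\kappa(\beta)$ stems, and between two consecutive ones it runs along the top or bottom of a trapezoid. In the limit each such passage contributes an angle $\pi$ to a single point of $X_0$. This point has cone angle $2\pi\kappa(\beta)$.

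Now rescale $X_s$ by $1/s$. Then $K$ has fixed size, while the lengths of the stems and the heights of the trapezoids tend to infinity. The limit based at $K$ is the surface $B$ obtained by attaching $2\kappa(\beta)$ half-planes to $K$ for each $\beta$. It carries a meromorphic differential with a pole of order $\kappa(\beta)+1\ge2$ for each $\beta$, and each of its components contains a saddle connection.

Thus $X_s$ contains arbitrarily large compact parts of $B$, scaled by $s$. It also contains, with distortion tending to one, arbitrarily large compact parts of $X_0$ minus the points above. The rest of $X_s$ consists of one annulus around each $\beta$. Hence $X_s$ converges to the stable pointed curve obtained by joining $X_0$ to the poles of $B$. The differentials converge at scale $1$ on all of $X_0$ and at scale $s$ on all of $B$. By compactness a subsequence converges to a multi-scale differential, which has the description in (3).
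\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S:T1}

If $K$ is empty then $N=0$, so suppose that it is not. Let $b$ be the limit in Proposition~\ref{P:path}(3), and let $U$ be the chart around $b$ given by Theorem~\ref{T:MS}. The fundamental group of $U-\{t=0\}$ is $\Z$. By the plumbing equations, the monodromy of a generator is the product of the Dehn twists about the curves $\beta$, raised to the powers $L/\kappa(\beta)$. These curves are disjoint, so $N^2=0$ and the generator acts on $H^1(X,\Sigma;\R)$ by $I\pm LN$.

Since $\M$ is algebraic, its closure defines an analytic subvariety of $U$. Let $V$ be the normalization of this subvariety. Over $t\ne0$, normalization separates the branches of $\M$. Their tangent spaces therefore form a flat subbundle of relative cohomology on this part of $V$.

The surfaces $(X_s,\omega_s)$, together with the branches tangent to $T$, determine points of $V$. Normalization is a finite map, so a subsequence of them converges to a point $\tilde b\in V$ over $b$. Let $W$ be a connected neighborhood of $\tilde b$. Since $W$ is normal, $W^\circ=W-\{t=0\}$ is connected.

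There is a holomorphic disk in $W$ through $\tilde b$ on which $t$ does not vanish identically. A small circle in this disk winds a positive number $m$ of times around $\{t=0\}$. Join the circle, inside $W^\circ$, to one of the points $(X_s,\omega_s)$. The monodromy of the resulting loop preserves $T$, and it equals
\[ (I\pm LN)^m=I\pm mLN. \]
Hence $N(T)\subseteq T$. Applying $N$ to $[\re\omega]\in T$ shows that $\tau\in T$. \qed

\begin{rem}
The proof shows that a power of the multitwist with exponents $L/\kappa(\beta)$ is the monodromy of a loop in $\M$. The weights are also compatible with branched covers. If $\tilde\beta$ covers $\beta$ with degree $d$, then its holonomy and its winding number are both multiplied by $d$.
\end{rem}

\section{Proof of Theorem~\ref{T2}}\label{S:T2}

If $K$ is empty then both sides are zero, because $p(T)$ is symplectic. Suppose that $K$ is nonempty. For $v,w\in T$, the intersection pairing satisfies
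\begin{equation}\label{E:pair}
\langle p(Nv),p(w)\rangle=\pm\sum_\beta\frac{v(\beta)\,w(\beta)}{\kappa(\beta)}.
\end{equation}

The boundary curves are disjoint from $K$, so $N(T)\subseteq T_K$ by Theorem~\ref{T1}. Each boundary curve is homologous in $X$ to a cycle in $K$, so every $w\in T_K$ vanishes on it. By~\eqref{E:pair}, $p(N(T))$ is contained in $p(T_K)\cap p(T_K)^\perp$.

Conversely, let $u\in T_K$ satisfy $p(u)\in p(T_K)^\perp$. By Proposition~\ref{P:path}(1) and Theorem~\ref{T:CW}, $T_K$ is the real tangent space at $(X_0,\omega_0)$ to a branch of an invariant subvariety. The identification of $T_K$ with a subspace of $H^1(X_0,\Sigma_0;\R)$ respects intersection pairings. Indeed, on both surfaces they are computed by closed forms with compact support in $X-(K\cup\Sigma)$.

By Lemma~\ref{L:symp}, $u$ vanishes on the absolute homology of $X_0$, and hence on every closed curve in $X-K$. It also vanishes on every closed curve in a regular neighborhood of $K$. So $p(u)$ vanishes on all closed curves disjoint from the boundary curves, which means that it is a linear combination of the classes $p(\beta^*)$. In particular, $p(u)$ is orthogonal to
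\[ A=\{p(w): w\in T,\ w(\beta)=0\text{ for all }\beta\}. \]

The sum in~\eqref{E:pair} is a positive semidefinite form. Taking $v=w$ shows that $p(N(T))^\perp\subseteq A$, and the opposite inclusion is immediate. Since $p(T)$ is symplectic, $p(u)\in A^\perp=p(N(T))$. \qed

\section{Periodic Points - Proof of Theorem~\ref{T3}}\label{S:T3}

\begin{ass}\label{A2}
In this section $\M$ has no rel.
\end{ass}

The first lemma is known; compare Mirzakhani-Wright~\cite{MW}. We include the short proof.

\begin{lemma}\label{L:heights}
The ratio of the heights of two $\M$-parallel cylinders is locally constant on $\M$.
\end{lemma}
\begin{proof}
Let $\gamma_i$ and $c_i$ be the core curves and circumferences of the cylinders in an equivalence class. The deformation in Theorem~\ref{T:W} is a linear flow on the torus of twist parameters of these cylinders. The closure of its orbit is a subtorus in $\M$, whose dimension is that of the $\Q$-span of the moduli.

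If this dimension were at least two, then $T$ would contain a nonzero vector $\sum q_i\gamma_i^*$ with $\sum q_ic_i=0$. Since the cylinders are $\M$-parallel, this vector pairs trivially with all of $T$. It would then lie in $\ker p$ by Theorem~\ref{T:basic}, contrary to Assumption~\ref{A2}. So ratios of moduli are always rational, and by continuity they are locally constant. Ratios of circumferences are locally constant by definition.
\end{proof}

\begin{defn}
Let $C$ be a cylinder of height $h$ with core curve $\gamma$, and let $T_\gamma=\{v\in T:v(\gamma)=0\}$. The \emph{polytope} $P(C)\subseteq T_\gamma^*$ is the convex hull of the functionals $v\mapsto v(a)/h$, where $a$ ranges over the saddle connections that cross $C$ from bottom to top.
\end{defn}

There are finitely many such functionals, since twisting $a$ about $\gamma$ does not change its restriction to $T_\gamma$.

\begin{prop}\label{P:polytope}
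Any two $\M$-parallel cylinders, oriented consistently, have the same polytope.
\end{prop}
\begin{proof}
We may suppose that the cylinders are horizontal. They determine the same space $T_\gamma$. For small $v\in T_\gamma$, they persist as horizontal cylinders on the surface with periods $[\omega]+iv$. The new height of $C$ is the least vertical distance from a singularity that was on its bottom to one that was on its top. This distance is
\[ h+\min_a v(a)=h\Big(1+\min_{f\in P(C)}f(v)\Big). \]
By Lemma~\ref{L:heights}, the factor in parentheses is the same for both cylinders. The two polytopes therefore have the same support function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}:]
In each part we mark one or two periodic points and let $\M'$ be the orbit closure of the marked surface. Each of these points moves in a family that is finite over $\M$, so $\dim\M'=\dim\M$. Forgetting the points identifies the tangent spaces. Thus $\M'$ has no rel and has the same rank $k$ as $\M$.

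\medskip
\noindent \textbf{Part 1: Segments from periodic points}

Suppose that the segment is horizontal and that $(X,\omega)$ has no horizontal saddle connection. Mark the periodic endpoints of the segment. On the marked surface, $K$ is nonempty. It is a union of trees, each containing at most one point of the original set $\Sigma$.

Shrinking these trees as in Proposition~\ref{P:path} does not change the genus or the orders of the zeros. So the closure of $\M'$, in the space where the new marked points may collide with each other and with $\Sigma$, meets the locus of collisions. This locus is a divisor in a smooth orbifold, and hence its intersection with the closure of $\M'$ has dimension $2k-1$.

On the other hand, by Theorem~\ref{T:CW} the tangent space to this intersection at a general point is a subspace of a tangent space to $\M'$. Collisions do not change absolute homology, so $p$ is injective on this subspace. Its dimension is then even by Theorem~\ref{T:basic}, a contradiction.

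\medskip
\noindent \textbf{Part 2: The two boundaries of a cylinder}

Mark a periodic point $x$ in the cylinder $C$. It divides $C$ into an upper cylinder $C^+$ and a lower cylinder $C^-$, which are $\M'$-parallel. Their common boundary contains no singularity other than $x$.

The differences of points of $P(C^+)$ therefore span the same subspace of $T_\gamma^*$ as the saddle connections on the top of $C$. The differences of points of $P(C^-)$ span the same subspace as the saddle connections on the bottom. By Proposition~\ref{P:polytope} these two subspaces agree. The claim follows, since both spans in $T^*$ contain the period of $\gamma$.

\medskip
\noindent \textbf{Part 3: Periodic points at two heights}

Suppose that $x$ and $y$ are periodic points on different closed geodesics of one cylinder. Marking them divides the cylinder into three. Let $D$ be the middle one and let $\cC$ be its $\M'$-equivalence class. After applying an element of $\GL(2,\R)$, we may suppose that $\cC$ is vertical and that the marked surface has no horizontal saddle connection.

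The horizontal flow is then minimal. By Theorem~\ref{T:W}, the core curves of $\cC$, weighted by the heights, form a transversal system. By Proposition~\ref{P:path}, $\M'$ contains a surface $X_0$ that is covered by cylinders with these core curves. The tangent space there is still $T$, so all of these cylinders are $\M'$-parallel.

The only stems that reach the core curve of $D$ start at $x$ or $y$, because any other stem would first meet the core curve of one of the two neighboring cylinders. On $X_0$, each boundary of $D$ thus passes through exactly one singularity, and does so once. So $P(D)$ is a single point. By Proposition~\ref{P:polytope}, every cylinder of $\cC$ on $X_0$ has this point as its polytope.

It follows that every $v\in T_\gamma$ vanishes on all vertical saddle connections of $X_0$. Its values on the cross curves of all the cylinders are determined by its value on a cross curve of $D$. These saddle connections generate relative homology, so $\dim T_\gamma\le1$. Hence $\dim T\le2$ and $\M$ has rank one.
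\end{proof}

\end{document}
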